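\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Bel}{Bel}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
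\numberwithin{equation}{section}

\begin{document}

\title{Conformal welding has contractible fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized solutions of any solvable conformal welding problem form a contractible space, in the topology of uniform convergence together with convergence of area. Moreover, there is one solution curve such that every solution is a limit of deformations of it by Beltrami coefficients supported on the curve. Both statements hold for the homeomorphisms that are conformal off an arbitrary compact set in the plane. In particular, the images of a compact set under these homeomorphisms form a path connected family, which answers a question of Bishop.
\end{abstract}

\maketitle

\section{Introduction}

Let $h$ be an orientation-preserving homeomorphism of the unit circle. A \emph{solution} of the welding problem for $h$ is a pair of conformal maps $f,g$, from $\D$ and from $\D^*=\{|z|>1\}$, onto the interior and the exterior of a Jordan curve $\Gamma\subset\C$, whose boundary values satisfy $f=g\circ h$. We normalize by $g(z)=z+O(1/z)$ at infinity and write $\mathcal S(h)$ for the set of solutions. When $\mathcal S(h)$ is non-empty, $h$ is called a \emph{conformal welding}. We say that a sequence of solutions converges if the maps converge uniformly and the areas of the curves converge to the area of the limit curve.

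There is one elementary reason for a welding to have many solutions. If $\Gamma$ has positive area, we can solve the Beltrami equation with a coefficient supported on $\Gamma$, and compose $f$ and $g$ with the resulting map. We call the new solution a \emph{Beltrami deformation} of the old one. In this paper we show that, up to taking limits, this accounts for all non-uniqueness.

\begin{theorem}\label{thm:welding}
For every conformal welding $h$, the space $\mathcal S(h)$ is contractible. It contains a solution whose Beltrami deformations are dense in $\mathcal S(h)$.
\end{theorem}

For quasisymmetric $h$ the space $\mathcal S(h)$ is a single point. At the other extreme are the flexible curves of Bishop \cite{Bishop94,Bishop07}, which can be moved close to any other Jordan curve without changing their welding. Rodriguez \cite{Rodriguez} proved that the welding of a flexible curve has a solution of each Hausdorff dimension in $[1,2]$, and one of positive area. A curve of zero area has no Beltrami deformations other than itself, so the solution in Theorem \ref{thm:welding} has to be chosen with care.

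Theorem \ref{thm:welding} is a case of a result about compact sets. For $K\subset\C$ compact, let $\CH(K)$ be the set of homeomorphisms of the sphere that are conformal off $K$. The set $K$ is \emph{conformally removable} if they are all M\"obius maps. Each of them is, in a unique way, a M\"obius map composed with an element of
$$X(K)=\{\phi\in\CH(K)\colon \phi(z)=z+O(1/z)\text{ at }\infty\}.$$
In $X(K)$ we say that $\phi_n\to\phi$ if the convergence is uniform and the area of $\phi_n(K)$ tends to the area of $\phi(K)$. Equivalently, the maps converge uniformly and in the Dirichlet norm of $\C\setminus K$. We write $f^\mu$ for the principal solution of the Beltrami equation with coefficient $\mu$.

\begin{theorem}\label{thm:main}
Let $K\subset\C$ be compact.
\begin{enumerate}[label=(\roman*)]
\item For every $\phi_*$ in a dense $G_\delta$ subset of $X(K)$, the maps $f^\mu\circ\phi_*$, with $\mu$ supported on $\phi_*(K)$, are dense in $X(K)$.
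\item $X(K)$ is an absolute retract. In particular, it is contractible and locally contractible.
\end{enumerate}
\end{theorem}

If $(f,g)\in\mathcal S(h)$ has curve $\Gamma$, then $\phi\mapsto(\phi\circ f,\phi\circ g)$ is a homeomorphism from $X(\Gamma)$ onto $\mathcal S(h)$. Hence Theorem \ref{thm:main} contains Theorem \ref{thm:welding}.

Bishop asked about the connectedness of the set of $\CH$-images of a non-removable curve, and in particular whether this set can be totally disconnected \cite[Question 14]{BishopHard}. Rodriguez \cite{Rodriguez} showed that it is not totally disconnected when the curve is flexible. To our knowledge, connectedness was not known even in that case. Since the M\"obius group is path connected, Theorem \ref{thm:main} gives a complete answer.

\begin{corollary}\label{cor:connected}
For every compact $K\subset\C$, the space $\CH(K)$ is path connected in the topology of uniform convergence, and $\{\phi(K)\colon\phi\in\CH(K)\}$ is path connected in the Hausdorff metric.
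\end{corollary}

Thus a non-removable set always admits non-M\"obius maps in $\CH(K)$ arbitrarily close to the identity. Also, if $\phi_*(K)$ has zero area in Theorem \ref{thm:main}(i), then $X(K)$ is a point. This gives the following by-product, which was proved for flexible curves in \cite{Rodriguez}; compare \cite[Question 2]{Bishop94}.

\begin{corollary}\label{cor:area}
If $K$ is not conformally removable, then $\phi(K)$ has positive area for all $\phi$ in an open dense subset of $X(K)$.
\end{corollary}

The closest recent work concerns the question of when $X(K)$ is a single point. OpenAI \cite[Theorem 5.1]{OpenAI} proved that a totally disconnected, conformally removable set is removable for continuous $W^{1,2}$ functions. Ntalampekos \cite{Ntalampekos} extended this to all compact sets by a reduction to totally disconnected subsets. We follow the same division into two cases. As in \cite{OpenAI}, we also construct a homeomorphism by eliminating the non-degenerate components of an omitted set, while keeping track of continuous functions of finite energy. There the tracked functions must have pairwise joint images of zero area on the set. Here we must treat all functions at once, and this requires a different method.

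We use no result from \cite{OpenAI}. For general $K$ we use one result from \cite{Ntalampekos}, stated below as Theorem \ref{thm:Nt}. For Jordan curves, and hence for Theorem \ref{thm:welding}, it is not needed. We do not know whether $X(K)$ is contractible in the coarser topology of uniform convergence alone.

\subsection{Outline of the paper}

Call $\phi\in X(K)$ \emph{universal} if every continuous function with finite energy off $K$ can be approximated by smooth functions of $\phi$. We show that a universal map has the property in Theorem \ref{thm:main}(i), and then that universal maps exist.

\textbf{Section \ref{sec:prelim}} contains the preliminaries. In \textbf{Section \ref{sec:mu}} we start from a Sobolev map that is almost holomorphic off $K$ and uniformly close to a homeomorphism. We remove its folds, and read off a Beltrami coefficient on $K$ whose solution is close to it. The folds are removed by a replacement on the preimages of small squares, in the spirit of \cite{IKO}. The construction depends continuously on its data. In \textbf{Section \ref{sec:contract}} we use this to deform $X(K)$ into a convex set of Beltrami coefficients, assuming that a universal map exists. Convexity plays the same role here as in the work of Earle and Eells \cite{EarleEells}.

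In \textbf{Section \ref{sec:Phi}} we take $K$ totally disconnected and construct a conformal map $\Phi$ of $\C\setminus K$ that is universal, except that it may blow up points of $K$ into continua. It is an analogue of the classical half-sum of the horizontal and vertical slit maps \cite{Schiffer,AhlforsBeurling}. In \textbf{Section \ref{sec:shrink}} we shrink these continua by Beltrami deformations. In \textbf{Section \ref{sec:universal}} two applications of Baire's theorem complete the proof.

\subsection*{Notation}

We write $|E|$ for the area of $E$, $N_r(E)$ for its open $r$-neighborhood, and $D_R=\{|z|<R\}$. The Jacobian of $F$ is $J_F$, and $|DF|$ is the Hilbert--Schmidt norm of its derivative. The symbol $a\lesssim b$ means $a\le Cb$ with an absolute constant $C$; the constant $C_R$ depends only on $R$. The \emph{energy} of $u$ on a set is the integral of $|\nabla u|^2$ over it.

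\section{Preliminaries}\label{sec:prelim}

\subsection{Functions of finite energy off a compact set}

Let $K\subset\C$ be compact and $\Omega=\C\setminus K$. Let $\cD(K)$ be the space of continuous $u\colon\C\to\R$ that tend to $0$ at infinity, lie in $W^{1,2}_{\loc}(\Omega)$, and satisfy
$$\|u\|_K=\sup|u|+\|\nabla u\|_{L^2(\Omega)}<\infty.$$
It is a separable Banach space, and we use the same norm for complex-valued functions. Truncation near the value $0$ shows that the algebra $\cD_c(K)$ of compactly supported elements is dense. By mollification, a compactly supported continuous function in $W^{1,2}(\C)$ is a limit of functions in $C_c^\infty(\C)$.

For $\phi\in X(K)$ and $K\subset D_R$ we have
$$\int_{\Omega\cap D_R}|\phi'|^2=|\phi(D_R)|-|\phi(K)|.$$
Hence $\phi-\id\in\cD(K)$. The identity also shows that the topology of $X(K)$ is given by the metric $\|\phi-\psi\|_K$, because uniform convergence gives weak convergence of the derivatives in $L^2(\Omega\cap D_R)$. Adding $\sup|\phi^{-1}-\psi^{-1}|$ gives an equivalent complete metric, so $X(K)$ is a Baire space.

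Composition with $\phi\in X(K)$ is an isometry of $\cD(\phi(K))$ onto $\cD(K)$, and of $X(\phi(K))$ onto $X(K)$. If $K'\subset K$, then $\cD(K')\subset\cD(K)$, $X(K')\subset X(K)$ and $\|\cdot\|_K\le\|\cdot\|_{K'}$.

\begin{definition}
A map $\phi\in X(K)$ is \emph{universal} if $\{\eta\circ\phi\colon\eta\in C_c^\infty(\C)\}$ is dense in $\cD(K)$.
\end{definition}

\subsection{Quasiconformal mappings}

For the following facts see \cite[Chapters 3--5]{AIM}. For $E$ compact, let $\Bel(E)$ be the set of measurable $\mu$ that vanish off $E$ and satisfy $\|\mu\|_\infty<1$. The principal solution $f^\mu$ of $\dbar f=\mu\,\partial f$ belongs to $X(E)$. If $\mu_n\to\mu$ in measure and $\sup_n\|\mu_n\|_\infty<1$, then $f^{\mu_n}\to f^\mu$ uniformly and $D(f^{\mu_n}-f^\mu)\to0$ in $L^2(\C)$.

Quasiconformal changes of variable preserve $W^{1,2}_{\loc}$. Consequently, if $\phi$ is universal and $\mu\in\Bel(\phi(K))$, then $f^\mu\circ\phi$ is universal. For $W\in W^{1,2}_{\loc}$ and $f=f^\mu$, the chain rule gives
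\begin{equation}\label{eq:chain}
\int_\C|\dbar(W\circ f^{-1})|^2=\int_\C\frac{|\dbar W-\mu\,\partial W|^2}{1-|\mu|^2}.
\end{equation}

\subsection{Totally disconnected sets}\label{sec:tiles}

A \emph{cover by tiles} of a compact set is a finite family of disjoint closed Jordan polygons whose interiors cover it. If the set has connected complement, each of its neighborhoods contains such a cover. If it is totally disconnected, then its complement is connected and the tiles can be taken arbitrarily small.

Let $K$ be totally disconnected, and let $\Sigma$ be the set of univalent functions $G=z+O(1/z)$ on $\Omega$. The functions $G-\id$ are uniformly bounded, and $\Sigma$ is complete in the metric $\|G_1'-G_2'\|_{L^2(\Omega)}$. Convergence in this metric implies locally uniform convergence.

Put $E_G=\C\setminus G(\Omega)$. If $\{B_i\}$ is a cover of $K$ by tiles, the curves $G(\partial B_i)$ bound disjoint Jordan domains that cover $E_G$. Letting the tiles shrink, we see that $G^{-1}$ extends to a continuous map $\pi_G\colon\C\to\C$ whose fibers over the points of $K$ are the components of $E_G$. These components all have diameter less than $\delta$ if and only if some cover by tiles has $\diam G(\partial B_i)<\delta$ for all $i$. This is an open condition on $G\in\Sigma$. If all the components are points, then $G$ extends to an element of $X(K)$.

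\subsection{Harmonic coordinates on a quadrilateral}

Let $Q$ be a closed Jordan domain whose boundary is divided into bottom, right, top and left sides, in positive order. Let $a$ be measurable with $0<\eps\le a\le1$. Let $V_1$ minimize $\int_{\operatorname{int}Q}a|\nabla u|^2$ among the functions equal to $0$ on the left side and $1$ on the right side. Define $V_2$ in the same way with the bottom and top sides. Both problems are understood after mapping $Q$ conformally onto a rectangle.

\begin{lemma}[Alessandrini--Nesi \cite{AN}]\label{lem:AN}
The map $V=V_1+iV_2$ is continuous on $Q$, takes values in $[0,1]^2$, and satisfies $J_V\ge0$ almost everywhere in the interior of $Q$.
\end{lemma}

\begin{proof}
We recall the argument. Let $Q=[0,m]\times[0,1]$ and extend $a$ by even reflections. Reflect $V_j$ oddly across the sides where it is constant, and evenly across the other two. Then $\operatorname{div}(a\nabla V_j)=0$ in the plane, and $V-(x/m+iy)$ is doubly periodic. Continuity follows from interior H\"older regularity, and the range from the maximum principle.

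If $a$ is smooth, the gradient of a non-trivial linear combination of $V_1,V_2$ is a vector field on a torus whose zeros are isolated and have negative index. Hence it has no zeros. So $J_V$ never vanishes, and it has positive mean. In general, approximate $a$ almost everywhere by smooth weights; the solutions converge in $W^{1,2}_{\loc}$.
\end{proof}

\section{Construction of $\mu$}\label{sec:mu}

In this section we turn an approximate solution into an exact one. Fix a compact set $E$ and $R>0$, and put $\Omega=\C\setminus E$. We call $(\phi,w,r,\eps)$ \emph{admissible} if $r,\eps\in(0,1]$ and:
\begin{enumerate}[label=(\alph*)]
\item $\phi$ is an orientation-preserving homeomorphism of $\C$, and the set $U=\phi^{-1}(N_{4r}(\phi(E)))$ is contained in $D_R$;
\item $w\in W^{1,2}_{\loc}(\C)$ is continuous, it is holomorphic on $\{|z|>R\}$, and $w(z)=z+O(1/z)$;
\item $\sup|w-\phi|\le r/20$.
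\end{enumerate}
No regularity is assumed of $\phi$, and no injectivity of $w$. The error of these data is
\begin{equation}\label{eq:Delta}
\Delta=\int_\Omega|\dbar w|^2+\int_{U\cap\Omega}|Dw|^2+\eps\Big(|E|+\int_U|Dw|^2\Big).
\end{equation}

\begin{proposition}[Construction of $\mu$]\label{prop:mu}
To all admissible data one can assign $\mu\in\Bel(E)$, with $|\mu|\le(1+\eps^2)^{-1}$, so that the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $\Delta\le1$, then
$$\|D(f^\mu-w)\|_{L^2(\Omega)}\lesssim\Delta^{1/2},\qquad \sup|f^\mu-\phi|\le2r+C_R\Delta^{1/4}.$$
\item Suppose admissible data satisfy $r_n\to r$, $\eps_n\to\eps$, $\phi_n\to\phi$ uniformly, and $w_n\to w$ uniformly and in $W^{1,2}_{\loc}$, with admissible limit. Then $\mu_n\to\mu$ in measure.
\end{enumerate}
\end{proposition}

Let $a=1$ on $\Omega$ and $a=\eps$ on $E$. A \emph{cell} is the preimage under $\phi$ of a closed square of the grid with vertices $r\Z[i]$.

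\begin{lemma}[Removing folds]\label{lem:unfold}
There is a continuous $F\in W^{1,2}_{\loc}(\C)$, with $J_F\ge0$ almost everywhere, such that for every cell $Q$,
$$F(Q)\subset\phi(Q),\qquad \int_Qa|DF|^2\lesssim\int_Qa|Dw|^2.$$
\end{lemma}

\begin{proof}
By scaling the target we may assume $r=1$. Fix a smooth non-decreasing $s\colon\R\to\R$ with $s(t+1)=s(t)+1$ and $s=0$ on $[-1/4,1/4]$, and put $S(x+iy)=s(x)+is(y)$. Fix also a smooth $\beta\colon\R\to[0,1]$ that equals $1$ on $(-\infty,1/10]$ and $0$ on $[1/5,\infty)$.

Consider the cell $Q=\phi^{-1}([0,1]^2)$; the others are treated by translating the target. Let $V$ be as in Lemma \ref{lem:AN}, and write $w=w_1+iw_2$. By (c), $s(w_j)$ is a competitor for $V_j$, so
\begin{equation}\label{eq:V}
\int_{\operatorname{int}Q}a|DV|^2\lesssim\int_Qa|Dw|^2.
\end{equation}
For $j=1,2$ put
$$\alpha_j=\beta(V_j)\beta(w_j)+\beta(1-V_j)\beta(1-w_j).$$
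At most one of the two terms is non-zero at any point, so $0\le\alpha_j\le1$. Define $F=S(Y_1+iY_2)$ on $Q$, where
$$Y_1=(1-\alpha_2)V_1+\alpha_2w_1,\qquad Y_2=(1-\alpha_1)V_2+\alpha_1w_2.$$
Since $-1/20\le Y_j\le21/20$, we have $F(Q)\subset[0,1]^2$.

Where $\alpha_1>0$, the numbers $V_1$ and $w_1$ lie within $1/5$ of the same integer, and so does $Y_1$. On this open set $s(Y_1)=s(w_1)$ is locally constant, and $J_F=0$. The same holds for $s(Y_2)$ where $\alpha_2>0$. On the rest of $Q$ we have $F=S\circ V$, so $J_F\ge0$ almost everywhere there.

Near the left and right sides of $Q$ we have $\alpha_1=1$. Hence $Y_2=w_2$ and $s(Y_1)=s(w_1)$, that is, $F=S\circ w$. The same is true near the top and bottom sides. Therefore $F=S\circ w$ on a neighborhood of the union of the boundaries of the cells, and one coordinate of $F$ is locally constant there. This shows that $F$ is continuous, $F\in W^{1,2}_{\loc}$, and $J_F\ge0$ almost everywhere, even if those boundaries have positive area.

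Finally, $|V-w|\le2$ on $Q$, so $|DF|\lesssim|DV|+|Dw|$ in the interior of $Q$. Together with \eqref{eq:V} this gives the energy bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mu}]
Define $\mu=0$ on $\Omega$ and
\begin{equation}\label{eq:mu}
\mu=\frac{\dbar F\cdot\overline{\partial F}}{(1+\eps^2)|\partial F|^2+\eps^2}\quad\text{on }E.
\end{equation}
Put $\lambda=|\partial F|^2/((1+\eps^2)|\partial F|^2+\eps^2)$. Since $|\dbar F|\le|\partial F|$, we have $|\mu|\le\lambda\le(1+\eps^2)^{-1}$. Also $\mu\,\partial F=\lambda\,\dbar F$. Therefore, on $E$,
\begin{equation}\label{eq:defectE}
\frac{|\dbar F-\mu\,\partial F|^2}{1-|\mu|^2}\le(1-\lambda)|\partial F|^2\le\eps^2(1+|\partial F|^2).
\end{equation}

We prove (i). Away from $E$ we return to $w$, by setting
$$W=w+\chi(F-w),\qquad \chi=\min\{1,(2-\dist(w,\phi(E))/r)_+\}.$$
Then $W=F$ near $E$, $|W-\phi|\le2r$, and every cell that meets the support of $\chi$ lies in $U$. Since $|\nabla\chi|\le|Dw|/r$ and $|F-w|\le2r$, Lemma \ref{lem:unfold} gives
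$$\int_\Omega|D(W-w)|^2+\eps\int_E|DF|^2\lesssim\int_Ua|Dw|^2\le\Delta.$$
Let $f=f^\mu$ and $\Psi=W\circ f^{-1}$. By \eqref{eq:chain}, \eqref{eq:defectE} and the last estimate, $\|\dbar\Psi\|_2^2\lesssim\Delta$. The function $\dbar\Psi$ is supported in $f(\overline{D_R})\subset\overline{D_{2R}}$, and $\Psi-\id$ vanishes at infinity. So $\Psi-\id$ is the Cauchy transform of $\dbar\Psi$, and for every disk $B$ of radius $2$,
\begin{equation}\label{eq:Psi}
\int_\C|D(\Psi-\id)|^2\lesssim\Delta,\qquad\int_B|\Psi-\id|^2\le C_R\Delta.
\end{equation}
Since $f$ is conformal on $\Omega$, the first bound gives $\int_\Omega|D(W-f)|^2\lesssim\Delta$. This proves the first estimate in (i).

Fix $y\in\C$ and $\rho=\Delta^{1/4}$. Apply the one-dimensional Sobolev inequality on the circles about $y$ with radii in $(\rho,2\rho)$, and average. By \eqref{eq:Psi}, on one of these circles $|\Psi-\id|\le C_R\Delta^{1/2}/\rho$. The homeomorphism $\phi\circ f^{-1}$ is within $2r$ of $\Psi$, and its value at $y$ lies in the convex hull of its values on that circle. Hence
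$$|\phi(f^{-1}(y))-y|\le2\rho+2r+C_R\Delta^{1/2}/\rho,$$
which is the second estimate.

We prove (ii). By \eqref{eq:mu} it suffices to show that $DF_n\to DF$ in measure on $E$. Fix a cell $Q$ and the corresponding cells $Q_n$. Let $g_n\colon[0,1]^2\to Q_n$ be a linear map onto a rectangle followed by the conformal map that matches the vertices, and define $g$ likewise for $Q$. Since $\phi_n^{-1}\to\phi^{-1}$ locally uniformly, the parametrized curves $\partial Q_n$ converge uniformly to $\partial Q$. By Rad\'o's theorem \cite[Theorem 2.11]{Pommerenke}, $g_n\to g$ uniformly, and therefore also smoothly in the interior.

The maps $V_n\circ g_n$ solve uniformly elliptic problems on the unit square whose coefficients converge in measure. Hence they converge to $V\circ g$ in $W^{1,2}$. They also converge uniformly, by the H\"older estimate for the reflected solutions. Thus $DF_n\to DF$ in measure on compact subsets of the interior of $Q$.

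Now suppose that $x_n\in Q_n$ and $x_n\to x\in\partial Q$. Then $g_n^{-1}(x_n)\to g^{-1}(x)$, so one of the two functions $\alpha_j$ of $Q_n$ equals $1$ at $x_n$ for large $n$. It follows that each point on the boundary of a cell has a fixed neighborhood on which $F_n=r_nS(w_n/r_n)$ for large $n$. There, too, $DF_n\to DF$ in measure.
\end{proof}

\section{Universal maps and contractibility}\label{sec:contract}

In this section we prove that a single universal map controls all of $X(K)$.

\begin{theorem}\label{thm:contract}
Suppose that $\phi_*\in X(K)$ is universal. Then the maps $f^\mu\circ\phi_*$, $\mu\in\Bel(\phi_*(K))$, are dense in $X(K)$, and $X(K)$ is an absolute retract.
\end{theorem}

\begin{proof}
After replacing $K$ by $\phi_*(K)$ we may assume that $\phi_*=\id$, so that $C_c^\infty(\C)$ is dense in $\cD(K)$. Consider the convex subset
$$\mathcal C=\{(\mu,k)\colon 0<k<1,\ |\mu|\le k1_K\text{ a.e.}\}$$
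of $L^2(\C)\times\R$. The map $\Pi\colon\mathcal C\to X(K)$, $\Pi(\mu,k)=f^\mu$, is continuous. We will construct a continuous map $\Lambda\colon X(K)\times(0,1]\to\mathcal C$ with
\begin{equation}\label{eq:Lambda}
\|\Pi(\Lambda(\phi,t))-\phi\|_K\le t.
\end{equation}

Fix $R$ with $K\subset D_{R/2}$. Put $\kappa=ct^4$, where $c>0$ is small in terms of $R$. We first choose $r=r(\phi,t)\in(0,\kappa)$ so that
$$\overline{N_{4r}(\phi(K))}\subset\phi(D_R),\qquad \big|\overline{N_{4r}(\phi(K))}\big|-|\phi(K)|<\kappa.$$
For fixed $(\phi,t)$, the allowed values of $r$ form an interval with left endpoint $0$. The conditions are open in $(\phi,t,r)$: the area of the closed neighborhood is upper semicontinuous, and $|\phi(K)|$ is continuous on $X(K)$. A partition of unity therefore gives a continuous choice of $r$.

Next fix $\chi\in C_c^\infty(D_R)$ with $\chi=1$ on $D_{R/2}$. For $\eta\in C_c^\infty(\C;\C)$ put $w=\phi+\chi(\id+\eta-\phi)$. By universality, some $\eta$ satisfies $\|w-\phi\|_K<r/20$. This condition is convex in $\eta$ and open in $(\phi,t)$. So a locally finite partition of unity gives a choice of $w=w(\phi,t)$ that is continuous in the uniform norm and in $W^{1,2}_{\loc}(\C)$. Finally, let
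$$\eps=\kappa\Big(1+|K|+\int_{D_R}|Dw|^2\Big)^{-1}.$$

These data are admissible for $E=K$. The map $\phi$ is conformal on $\Omega$, so
$$\int_{U\cap\Omega}|D\phi|^2=2\,|N_{4r}(\phi(K))\setminus\phi(K)|<2\kappa,$$
and hence $\Delta\lesssim\kappa$. Let $\Lambda(\phi,t)=(\mu,(1+\eps^2)^{-1})$, with $\mu$ from Proposition \ref{prop:mu}. Part (ii) of that proposition shows that $\Lambda$ is continuous, and part (i) gives \eqref{eq:Lambda} when $c$ is small.

Density follows from \eqref{eq:Lambda}. Moreover, $\Pi\circ\Lambda$ extends to a homotopy on $X(K)\times[0,1]$ that is the identity at $t=0$. At $t=1$ it factors through the convex set $\mathcal C$, so $X(K)$ is contractible.

Given an open cover of $X(K)$, choose a continuous $t(\phi)\in(0,1]$ so that the ball of radius $2t(\phi)$ about $\phi$ lies in a member of the cover. Then $\phi\mapsto\Pi(\Lambda(\phi,t(\phi)))$ factors through $\mathcal C$, and it is joined to the identity by a homotopy whose tracks lie in members of the cover. The convex set $\mathcal C$ is an absolute retract. By Hanner's theorem \cite{Hanner}, a separable metric space that is dominated in this way by an absolute neighborhood retract, for every open cover, is an absolute neighborhood retract. Being contractible, $X(K)$ is an absolute retract.
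\end{proof}

\section{Construction of $\Phi$}\label{sec:Phi}

In this section $K$ is totally disconnected and $K\subset D_{R/2}$. Let $\cH$ be the closure of $\{\nabla u\colon u\in\cD(K)\}$ in $L^2(\Omega;\R^2)$. For $G\in\Sigma$, let $\cH_G$ be the closure of $\{\nabla(\eta\circ G)\colon\eta\in C_c^\infty(\C)\}$.

\begin{proposition}[Construction of $\Phi$]\label{prop:Phi}
There is $\Phi\in\Sigma$ with $\cH_\Phi=\cH$.
\end{proposition}

Since $\Omega$ is connected, each element of $\cH$ is the gradient of some $u\in W^{1,2}_{\loc}(\Omega)$, and we write $u\in\cH$. By the Poincar\'e inequality, there are $u_n\in\cD_c(K)$ and constants $c_n$ such that $\nabla u_n\to\nabla u$ in $L^2(\Omega)$ and $u_n+c_n\to u$ in $L^2_{\loc}(\Omega)$. We record two facts.
\begin{enumerate}[label=(H\arabic*)]
\item If $u_1,u_2\in\cH$ and $\eta\in C_c^\infty(\R^2)$, then $\eta(u_1,u_2)\in\cH$.
\item Let $u$ have finite energy on $\Omega$. If $u$ agrees near $K$ with an element of $\cH$ or of $W^{1,2}_{\loc}(\C)$, then $u\in\cH$. If it agrees near $K$ with $\zeta\circ G$ for some $\zeta\in W^{1,2}_{\loc}(\C)$, then $u\in\cH_G$.
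\end{enumerate}
The first follows from the chain rule applied to the approximations. The second holds because gradients of functions in $C_c^\infty(\C)$ are dense among the square integrable gradient fields on $\C$.

We now define slit maps adapted to $\cH$. Fix a smooth $\chi$ that vanishes on $D_{R/2}$ and equals $1$ off $D_{3R/4}$. Let $p$ be a polynomial in $z$. The Laplacian $\nabla^2(\chi\re p)$ has compact support in $\Omega$ and integral zero. By the Poincar\'e inequality and the Riesz theorem, there is $u_p\in\cH$ with
\begin{equation}\label{eq:up}
\int_\Omega\nabla u_p\cdot\nabla\eta=\int_\Omega\eta\,\nabla^2(\chi\re p)\qquad\text{for all }\eta\in\cH.
\end{equation}
Then $u=u_p+\chi\re p$ satisfies $\int_\Omega\nabla u\cdot\nabla\eta=0$ for all $\eta\in\cD_c(K)$. Taking $\eta$ smooth, we see that $u$ is harmonic in $\Omega$, and that the form $*du$, extended by zero to $K$, is weakly closed in $\C$. So $u$ has a single-valued harmonic conjugate $v$ on $\Omega$, which extends to a function in $W^{1,2}_{\loc}(\C)$, and
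\begin{equation}\label{eq:orth}
\int_\Omega d\eta\wedge dv=0\qquad\text{for all }\eta\in\cD_c(K).
\end{equation}
Let $\psi_p=u+iv$. Since $u_p$ has finite energy, $\psi_p-p$ is holomorphic at infinity. We choose the constants so that it vanishes there. The map $p\mapsto\psi_p$ is then linear over $\R$.

\begin{lemma}[Argument principle]\label{lem:argument}
Let $\rho>R$. If $\psi_p$ is injective on $\partial D_\rho$, then it is injective on $\Omega\cap D_\rho$.
\end{lemma}

\begin{proof}
Let $a,b\in C_c^\infty(\R)$ have primitives $A,B$. Choose smooth $v_n\to v$ in $W^{1,2}_{\loc}(\C)$ and almost everywhere. Apply \eqref{eq:orth} to $b(v_n)\eta$ and let $n\to\infty$. Since $dv_n\wedge dv\to0$ in $L^1_{\loc}$, we obtain
$$\int_\Omega d\eta\wedge dB(v)=0\qquad\text{for all }\eta\in\cD_c(K).$$
Let $\chi_1\in C_c^\infty(D_\rho)$ equal $1$ near $K$. Approximating $u_p$ as above, we may take $\eta=\chi_1A(u)$ in this identity. Stokes' theorem applies to $(1-\chi_1)A(u)\,dB(v)$, and therefore
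$$\int_{\Omega\cap D_\rho}dA(u)\wedge dB(v)=\int_{\partial D_\rho}A(u)\,dB(v).$$
The left side is the integral of $a(x)b(y)$ times the number of preimages of $x+iy$ in $\Omega\cap D_\rho$. The right side is the integral of $a(x)b(y)$ times the winding number of $\psi_p(\partial D_\rho)$ about $x+iy$. So these two numbers agree almost everywhere, and almost every point has at most one preimage. Since $\psi_p$ is an open map, it is injective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Phi}]
For distinct $z_1,z_2\in\Omega$ write $[\psi]=\psi(z_1)-\psi(z_2)$. If $\alpha,\beta$ are real and not both zero, then
$$\alpha\psi_z+\beta\psi_{iz}=\psi_{(\alpha+i\beta)z}=(\alpha+i\beta)z+O(1/z)$$
is injective on large circles, and hence on $\Omega$. So $[\psi_z]$ and $[\psi_{iz}]$ are linearly independent over $\R$. The set of pairs $(z_1,z_2)$ is connected. Thus $\im([\psi_{iz}]\overline{[\psi_z]})$ has constant sign, which is positive by the behavior at infinity. Define
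$$\Phi=\tfrac12(\psi_z-i\psi_{iz})=z+O(1/z).$$
Then
\begin{equation}\label{eq:expand}
4|[\Phi]|^2\ge|[\psi_z]|^2+|[\psi_{iz}]|^2>0,
\end{equation}
so $\Phi\in\Sigma$. The real and imaginary parts of each $\psi_p$ agree near $K$ with elements of $\cH$. By (H1) and (H2), $\cH_\Phi\subset\cH$.

We claim that near $K$ each $\psi_p$ is a Lipschitz function of $\Phi$. Fix $\rho$ so large that
$$|\alpha[\psi_z]+\beta[\psi_{iz}]|\ge\tfrac12|\alpha+i\beta|\,|z_1-z_2|\qquad\text{for }z_1,z_2\in\partial D_\rho.$$
As $\psi_p$ is Lipschitz on this circle, there is $M$ such that $\psi_p-\alpha\psi_z-\beta\psi_{iz}$ is injective on it whenever $|\alpha+i\beta|>M$. Now take distinct $z_1,z_2\in\Omega\cap D_\rho$, and write $[\psi_p]=\alpha[\psi_z]+\beta[\psi_{iz}]$ with $\alpha,\beta$ real. Then $\psi_{p-(\alpha+i\beta)z}$ is not injective in $\Omega\cap D_\rho$. Lemma \ref{lem:argument} gives $|\alpha+i\beta|\le M$, and \eqref{eq:expand} gives $|[\psi_p]|\le2M|[\Phi]|$. This proves the claim. Lipschitz functions extend to the plane, so (H2) shows that $u_p\in\cH_\Phi$ for every $p$.

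Finally, let $g\in\cH$ be orthogonal to $\cH_\Phi$. Then $g$ is harmonic in $\Omega$ and has finite energy, so $g=\re\sum_{n\ge0}c_nz^{-n}$ near infinity. For $p=\lambda z^n$ with $n\ge1$, \eqref{eq:up} and Green's formula give
$$0=\int_\Omega\nabla u_p\cdot\nabla g=\int_\Omega g\,\nabla^2(\chi\re p)=2\pi n\re(\lambda c_n).$$
Hence $g$ is constant near infinity, and therefore on the connected set $\Omega$. So $\cH_\Phi=\cH$.
\end{proof}

Approximation in energy can be made uniform as well.

\begin{lemma}\label{lem:uniform}
Let $G\in\Sigma$ satisfy $\cH_G=\cH$. For $u\in\cD(K)$ and $\delta>0$ there is $\eta\in C_c^\infty(\C)$ with
$$\sup|\eta-u\circ\pi_G|<\delta,\qquad\|\nabla(\eta\circ G-u)\|_{L^2(\Omega)}<\delta.$$
\end{lemma}

\begin{proof}
We may assume that $u$ has compact support. Cover $K$ by tiles $B_i$ so that $u$ oscillates by less than $\delta/4$ on each, and so that the $L^2$ norm of $\nabla u$ on $\Omega\cap\bigcup B_i$ is less than $\delta/4$. Put $\tilde u=u\circ\pi_G$ and $P_i=\pi_G^{-1}(B_i)$. Choose smooth $\eta_n$ with $\nabla\eta_n\to\nabla\tilde u$ in $L^2(G(\Omega))$. After adding constants, $\eta_n\to\tilde u$ in $L^2_{\loc}(G(\Omega))$.

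Let $T_i$ be the truncation to the interval $u(B_i)$. Let $\chi_1$ be a smooth cutoff, supported in the interior of $\bigcup P_i$ and equal to $1$ near $E_G$. Define
$$\eta=\tilde u+\chi_1(T_i\circ\eta_n-\tilde u)\ \text{ on }P_i,\qquad\eta=\tilde u\ \text{ elsewhere}.$$
This function is continuous, compactly supported and in $W^{1,2}(\C)$, and $|\eta-\tilde u|\le\delta/4$. The term containing $\nabla\chi_1$ tends to zero in $L^2$ as $n\to\infty$. Hence the $L^2$ norm of $\nabla(\eta-\tilde u)$ on $G(\Omega)$ is at most $\delta/2+o(1)$. Take $n$ large and mollify.
\end{proof}

\section{Shrinking the omitted set}\label{sec:shrink}

The set $E_\Phi$ may have non-degenerate components. In this section we show that they can be made small. We consider compact sets $E$ with connected complement $\Omega$ and with the following property.
\begin{itemize}
\item[$(\star)$] For every compactly supported Lipschitz $\eta$ and every $\delta>0$, there is a Lipschitz $\eta'$ with $\|\nabla(\eta'-\eta)\|_{L^2(\Omega)}<\delta$ that oscillates by less than $\delta$ on each component of $E$.
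\end{itemize}
Property $(\star)$ is preserved by bi-Lipschitz maps of the plane. If $\cH_G=\cH$, then $E_G$ has it. Indeed, we approximate $\eta\circ G$ in energy by some $u\in\cD(K)$ and apply Lemma \ref{lem:uniform}, noting that $u\circ\pi_G$ is constant on the components of $E_G$.

\begin{proposition}[Shrinking]\label{prop:shrink}
Let $E$ be a compact set with connected complement $\Omega$ and with property $(\star)$. For every $\delta>0$ there is $\mu\in\Bel(E)$ such that $\|D(f^\mu-\id)\|_{L^2(\Omega)}<\delta$ and every component of $f^\mu(E)$ has diameter less than $\delta$.
\end{proposition}

We will construct data to which Proposition \ref{prop:mu} applies. Call a compact set \emph{$r$-thin} if each point of $10r\Z[i]$ is at distance less than $r$ from its complement. We first make $E$ thin by pushing narrow fingers of $\Omega$ into it, much as in the construction of flexible curves \cite{Bishop94,Bishop07}.

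\begin{lemma}[Fingers]\label{lem:fingers}
Let $E$ be compact and $r,\delta>0$. There is a bi-Lipschitz homeomorphism $g$ of $\C$, equal to the identity off $N_r(E)$, such that $g(E)$ is $r$-thin and $\int_{\C\setminus E}|D(g-\id)|^2<\delta$.
\end{lemma}

\begin{proof}
Only finitely many lattice points violate the definition. For each of the others, mark a point of $\C\setminus E$ at distance less than $r$ from it. Suppose that $0$ is a violating point. Let $\rho=\dist(0,\C\setminus E)\ge r$ and choose $b\in\partial E$ with $|b|=\rho$. For small $\sigma>0$, let $\lambda(z)$ be a non-increasing Lipschitz function of $|z-b|$ that equals $1$ near $b$, vanishes for $|z-b|\ge\sigma$, and has energy less than $\sigma$. Put
$$g(z)=z-(\rho-r/2)\lambda(z)\frac{z}{|z|}\qquad(|z|\ge\rho),$$
and extend $g$ linearly along each radius of $D_\rho$.

On each ray from $0$, the distance $|z-b|$ increases with $|z|$ for $|z|\ge\rho$. So $g$ is bi-Lipschitz. It sends the points of $\C\setminus E$ near $b$ into $D_r$. It is the identity off $E\cup N_\sigma(\{b\})$, so for small $\sigma$ it fixes the marked points. Since $D_\rho\subset E$, we have
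$$\int_{\C\setminus E}|D(g-\id)|^2\lesssim\rho^2\sigma+\sigma^2.$$
Mark a point for $0$, and repeat with $g(E)$ and the next violating lattice point. At each step take $\sigma$ small in terms of the bi-Lipschitz constants of the earlier maps. The composition has the required properties.
\end{proof}

At scale $r$, a thin polygon looks like a tree. Trees carry the path metric in which each edge has length $1$.

\begin{lemma}[Trees]\label{lem:tree}
Let $P$ be an $r$-thin closed Jordan polygon. There are a finite tree $T$ and maps $\tau\colon P\to T$ and $\iota\colon T\to\C$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\tau$ is $(1/r)$-Lipschitz for the inner metric of $P$, the Lipschitz constant of $\iota$ is $\lesssim r$, and $|\iota\circ\tau-\id|\lesssim r$.
\item Each edge $e$ has an interior point $m_e$ with exactly two preimages on $\partial P$. The two open arcs of $\partial P$ between them are mapped into different components $T_e^+,T_e^-$ of $T\setminus\{m_e\}$.
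\item For each $e$, every component of $P\setminus\tau^{-1}(m_e)$ meets $\partial P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $o\in\partial P$ and let $d$ be the inner distance from $o$ in $P$. We use two standard facts about simple polygons. First, a shortest path from $o$ to an interior point can be prolonged, as a shortest path, until it meets $\partial P$. Second, $d$ is piecewise strictly monotone on $\partial P$.

We claim that if $C$ is a component of $\{d>t\}$, then
\begin{equation}\label{eq:level}
\diam(C\cap\{d\le t+2r\})\lesssim r.
\end{equation}
Move each point of $10r\Z[i]$ by less than $r$ to a point outside $P$, in general position, and join neighbors by segments. These segments cut $P$ along disjoint chords of length at most $12r$, into pieces of diameter at most $17r$. The adjacency graph of the pieces is a tree.

Let $x,y$ belong to the set in \eqref{eq:level}, and let $M$ be the median in this tree of the pieces containing $o$, $x$ and $y$. If $x\notin M$, then a chord of $M$ separates $x$ from both $o$ and $y$. A path from $x$ to $y$ in $C$ meets this chord, so $d>t-12r$ on the whole chord. The shortest path from $o$ to $x$ meets it too, so $\dist(x,M)\le14r$. The same holds for $y$, and \eqref{eq:level} follows.

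For $k\ge0$, a \emph{branch} of generation $k$ is a component of $\{d>kr\}$ that meets $\{d\ge(k+1)r\}$. By compactness there are finitely many branches. If there are none, let $T$ be a point and $\iota=o$. Otherwise, let $T$ be the rooted tree with one edge $e_C$ for each branch $C$. The edge $e_C$ starts at the end of the edge of the branch of the previous generation that contains $C$, or at the root if $k=0$. For a branch $C$ of generation $k$ put
$$\chi_C=1_C\cdot\min\{1,(d-kr)/r\}.$$
The branches containing a point $x$ form a chain, and $\chi_C(x)=1$ for all of them except possibly the last. Let $\tau(x)$ be the point at distance $\chi_C(x)$ along the edge of the last one, and let $\tau(o)$ be the root. This map is $(1/r)$-Lipschitz for the inner metric.

The preimage of $e_C$, without its initial vertex, lies in $C\cap\{d\le(k+2)r\}$. The closure of this preimage meets the preimage of the initial vertex. By \eqref{eq:level}, the preimage of each closed edge therefore has diameter $\lesssim r$. Let $\iota$ send each vertex to one of its preimages, and extend it affinely to the edges. This gives (i).

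A shortest path from $o$ to a point outside $C$ does not enter $C$. So both $C$ and $P\setminus C$ are path connected. Two such sets cannot interlace on $\partial P$, so $C\cap\partial P$ is an open arc; it is non-empty because shortest paths can be prolonged. On this arc $\chi_C$ is positive, and near the ends it decreases strictly to $0$. Thus (ii) holds if $m_{e_C}$ is the point of $e_C$ at a sufficiently small distance $\theta>0$ from its initial vertex.

Finally, a point with $\chi_C<\theta$ is joined to $o$ within $\{\chi_C<\theta\}$ by its shortest path. A point with $\chi_C>\theta$ is joined to $\partial P$ within $\{\chi_C>\theta\}$ by prolonging that path. This gives (iii).
\end{proof}

\begin{lemma}[Shrinking a thin set]\label{lem:thin}
Let $E$ be an $r$-thin compact set with connected complement $\Omega$ and with property $(\star)$. Let $N$ be a neighborhood of $E$ and let $\delta>0$. There are a Lipschitz map $w$ and a homeomorphism $\phi$ of $\C$, both equal to the identity off $N$, such that
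$$|w-\phi|\lesssim r,\qquad\int_\Omega|D(w-\id)|^2<\delta,$$
and $\diam\phi(C)\lesssim r$ for every component $C$ of $E$.
\end{lemma}

\begin{proof}
Cover $E$ by $r$-thin tiles in $N$, so that the total area of their intersections with $\Omega$ is as small as we wish. Off the tiles let $w=\phi=\id$. Fix a tile $P$, and take $T,\tau,\iota$ from Lemma \ref{lem:tree}.

By $(\star)$ there are Lipschitz maps $\eta_n\colon\C\to\C$ whose oscillations on the components of $E$ tend uniformly to zero, and such that $D\eta_n\to I$ in $L^2(\Omega\cap P)$. Since $\Omega$ is connected, we may add constants so that also $\eta_n\to\id$ in $L^2_{\loc}(\Omega)$ near $P$. Using a fixed cutoff that equals $1$ near $E\cap P$, we may then assume that $\eta_n=\id$ on $\partial P$.

Let $\varrho\colon\C\to P$ be a Lipschitz retraction. The part of $\Omega\cap P$ that $\eta_n$ maps outside the interior of $P$ has area tending to zero. So $D(\varrho\circ\eta_n)\to I$ in $L^2(\Omega\cap P)$ as well. For large $n$, the map $\tau_0=\tau\circ\varrho\circ\eta_n\colon P\to T$ is Lipschitz, equals $\tau$ on $\partial P$, and satisfies
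\begin{equation}\label{eq:tau0}
\int_{\Omega\cap P}|D(\iota\circ\tau_0)|^2\lesssim|\Omega\cap P|,\qquad\diam\tau_0(C)\le1
\end{equation}
for every component $C$ of $E\cap P$. The implied constant does not depend on $P$.

Next we restore property (iii) of Lemma \ref{lem:tree}. For an edge $e$, replace the map by the constant $m_e$ on every component of the complement of the preimage of $m_e$ that does not meet $\partial P$. The result is Lipschitz and has the same boundary values. The operation does not increase the integrand in \eqref{eq:tau0}. The new image of a continuum is either a point or a subset of the old image. So \eqref{eq:tau0} is preserved.

The operation also preserves (iii) for any edge $e'$ that was treated earlier. To see this, suppose that $m_e\in T_{e'}^+$. The components of the preimage of $T_{e'}^-$ avoid the preimage of $m_e$ and meet $\partial P$, so they are unchanged. Each region added to the preimage of $T_{e'}^+$ is attached to that preimage along its boundary. After treating all the edges we obtain a map $\tau_1$ that equals $\tau$ on $\partial P$ and satisfies \eqref{eq:tau0}, (ii) and (iii).

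Fix an edge $e$, and let $p_e,q_e\in\partial P$ be the two points in (ii). By (ii) and (iii), the relatively open sets $\tau_1^{-1}(T_e^\pm)$ are connected. Let $A^\pm\subset\tau_1^{-1}(T_e^\pm)$ be the preimages of the two components of $T\setminus\operatorname{int}e$. These sets are compact, so they lie in disjoint continua $\widehat A^\pm\subset\tau_1^{-1}(T_e^\pm)$ that meet $\partial P$.

Each of these continua misses one of the two closed boundary arcs from $p_e$ to $q_e$, so neither separates $p_e$ from $q_e$ in $P$. By the Phragm\'en--Brouwer property of the disk, their union does not either. Hence there is a cross-cut $\gamma_e^1$ of $P$, from $p_e$ to $q_e$, that avoids both. It lies in $\tau_1^{-1}(\operatorname{int}e)$ and separates $A^+$ from $A^-$. The same argument for $\tau$ gives a cross-cut $\gamma_e$ with the same endpoints.

The cross-cuts $\gamma_e^1$ are pairwise disjoint, and so are the $\gamma_e$. By the Schoenflies theorem there is a homeomorphism $\phi$ of $P$, equal to the identity on $\partial P$, with $\phi(\gamma_e^1)=\gamma_e$ for all $e$. It preserves the two sides of each cross-cut. Therefore no full edge lies between $\tau_1(x)$ and $\tau(\phi(x))$, and
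\begin{equation}\label{eq:treeclose}
\dist(\tau_1(x),\tau(\phi(x)))\le2\qquad\text{for all }x\in P.
\end{equation}

Define $w=\id+\iota\circ\tau_1-\iota\circ\tau$ on $P$; this is the identity on $\partial P$. By \eqref{eq:treeclose} and (i), both $w$ and $\phi$ are at distance $\lesssim r$ from $\iota\circ\tau_1$. So $|w-\phi|\lesssim r$, and $\diam\phi(C)\lesssim r$ by \eqref{eq:tau0}. Finally, \eqref{eq:tau0} and (i) give
$$\int_{\Omega\cap P}|D(w-\id)|^2\lesssim|\Omega\cap P|.$$
The sum over the tiles is less than $\delta$ if their total area in $\Omega$ was chosen small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shrink}]
Let $r>0$ be small. Lemma \ref{lem:fingers} gives a map $g$, equal to the identity off $N_r(E)$, with $g(E)$ $r$-thin and $\int_\Omega|D(g-\id)|^2<r$. Apply Lemma \ref{lem:thin} to $g(E)$ and $N=N_r(E)$, with an energy bound that is small in terms of $r$ and the bi-Lipschitz constant of $g$. Compose the two resulting maps with $g$. We obtain a Lipschitz map $w$ and a homeomorphism $\phi$, both equal to the identity off $N_r(E)$, such that
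$$|w-\phi|\le Lr,\qquad\int_\Omega|D(w-\id)|^2\lesssim r,\qquad\diam\phi(C)\le Lr$$
for all components $C$ of $E$. Here $L$ is an absolute constant.

Apply Proposition \ref{prop:mu} with mesh $20Lr$ and a fixed large $R$. The set $U$ is contained in $N_{(80L+1)r}(E)$. Hence, for $\eps$ small enough,
$$\Delta\lesssim r+|N_{(80L+1)r}(E)\setminus E|,$$
and the right side tends to zero with $r$. Therefore $\|D(f^\mu-\id)\|_{L^2(\Omega)}$ and $\sup|f^\mu-\phi|$ tend to zero with $r$. So do the diameters of the sets $f^\mu(C)$, uniformly in $C$.
\end{proof}

\section{Every compact set has a universal map}\label{sec:universal}

In this section we complete the proof of Theorem \ref{thm:main}. We begin with totally disconnected sets.

\begin{proposition}\label{prop:cantor}
If $K$ is totally disconnected, then the universal maps are dense in $X(K)$.
\end{proposition}

\begin{proof}
Let $\mathcal U=\{G\in\Sigma\colon\cH_G=\cH\}$, which is non-empty by Proposition \ref{prop:Phi}. For fixed $\eta\in C_c^\infty(\C)$, the map $G\mapsto\nabla(\eta\circ G)$ is continuous from $\Sigma$ to $L^2(\Omega)$. So the condition $\cH_G\subset\cH$ is closed. Since $\cH$ is separable, the condition $\cH\subset\cH_G$ is a countable intersection of open conditions. Hence $\mathcal U$ is a $G_\delta$ subset of a complete metric space, and it is a Baire space.

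If $G\in\mathcal U$ and $\mu\in\Bel(E_G)$, then $f^\mu\circ G\in\mathcal U$, by the quasiconformal invariance of $W^{1,2}$. The set $E_G$ has property $(\star)$. Thus Proposition \ref{prop:shrink} shows that, for each $n$, the open set
$$\{G\in\mathcal U\colon\text{all components of }E_G\text{ have diameter}<1/n\}$$
is dense in $\mathcal U$. Any $G$ in the intersection of these sets extends to some $\phi_*\in X(K)$, and $\phi_*$ is universal by Lemma \ref{lem:uniform}. The maps $f^\mu\circ\phi_*$ are then universal too, and they are dense by Theorem \ref{thm:contract}.
\end{proof}

To pass to general sets we need the following result. For disjoint non-empty compact sets $A,B\subset\C$, let $\capa_K(A,B)$ be the infimum of $\int_{\C\setminus K}|\nabla u|^2$ over the continuous $u\colon\C\to[0,1]$ in $W^{1,2}(\C\setminus K)$ that equal $0$ on $A$ and $1$ on $B$.

\begin{theorem}[{\cite[Theorems 1.2 and 1.3]{Ntalampekos}}]\label{thm:Nt}
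For every compact $K$, the quantity $\capa_K(A,B)$ is the infimum of $\capa_{K'}(A,B)$ over the totally disconnected compact sets $K'\subset K$.
\end{theorem}

\begin{lemma}\label{lem:reduce}
The union of the spaces $\cD(K')$, over the totally disconnected compact sets $K'\subset K$, is dense in $\cD(K)$.
\end{lemma}

\begin{proof}
Let $u\in\cD(K)$. We first give a direct proof when $K$ is a Jordan curve. Take a dense sequence $z_j$ in $K$, and decreasing open sets $O_n\subset\R$ that contain all the values $u(z_j)$ and whose lengths tend to zero. Put $u_n=\int_0^u1_{\R\setminus O_n}$. Then $u_n\to u$ in $\cD(K)$, because $\nabla u=0$ almost everywhere on the preimage of a null set. The function $u_n$ is locally constant on $u^{-1}(O_n)$. So $u_n\in\cD(K_n)$, where $K_n=K\setminus u^{-1}(O_n)$. This compact set contains no arc, so it is totally disconnected.

Now let $K$ be arbitrary. A finite union of totally disconnected compact sets is totally disconnected. So we may assume that $u\ge0$ and that $u$ is supported in some disk $D_R$. Fix $n$, and for $j\ge0$ let
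$$A_j=\{u\le j/n\}\cap\overline{D_{2R}},\qquad B_j=\{u\ge(j+1)/n\}.$$
Whenever $B_j\neq\emptyset$, the function $u_j=\min\{1,(nu-j)_+\}$ is a competitor for $\capa_K(A_j,B_j)$. Theorem \ref{thm:Nt} gives a totally disconnected compact set $K_j\subset K$ and a competitor $v_j$ for $\capa_{K_j}(A_j,B_j)$ with
$$\int_{\C\setminus K_j}|\nabla v_j|^2\le\int_\Omega|\nabla u_j|^2+1/n.$$
We may set $v_j=0$ off $D_{2R}$.

The function $v^{(n)}=\frac1n\sum_jv_j$ belongs to $\cD(\bigcup_jK_j)$, and $|v^{(n)}-u|\le1/n$. On $\Omega$, the gradient of $v_j$ vanishes almost everywhere outside $\{j<nu<j+1\}$, and these sets are disjoint. Hence
$$\limsup_{n\to\infty}\int_\Omega|\nabla v^{(n)}|^2\le\int_\Omega|\nabla u|^2.$$
Together with uniform convergence, this gives $v^{(n)}\to u$ in $\cD(K)$.
\end{proof}

\begin{theorem}\label{thm:universal}
For every compact $K\subset\C$, the universal maps form a dense $G_\delta$ subset of $X(K)$.
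\end{theorem}

\begin{proof}
For $u\in\cD(K)$ and $\delta>0$, the set
$$O(u,\delta)=\{\phi\in X(K)\colon\|u-\eta\circ\phi\|_K<\delta\text{ for some }\eta\in C_c^\infty(\C)\}$$
is open. Since $\cD(K)$ is separable, the universal maps form a countable intersection of such sets. So it suffices to show that $O(u,\delta)$ is dense.

Let $\phi_0\in X(K)$. After replacing $K$ by $\phi_0(K)$ and $u$ by $u\circ\phi_0^{-1}$, we may assume that $\phi_0=\id$. Lemma \ref{lem:reduce} gives a totally disconnected compact set $K'\subset K$ and $u'\in\cD(K')$ with $\|u-u'\|_K<\delta/2$. By Proposition \ref{prop:cantor}, there are maps $\phi\in X(K')\subset X(K)$ that are universal for $K'$ and have $\|\phi-\id\|_{K'}$ arbitrarily small. For each of them, some $\eta$ satisfies $\|u'-\eta\circ\phi\|_{K'}<\delta/2$. Since $\|\cdot\|_K\le\|\cdot\|_{K'}$, these maps lie in $O(u,\delta)$ and approach the identity in $X(K)$.
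\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Theorem \ref{thm:universal} and Theorem \ref{thm:contract}.
\end{proof}

\begin{remark}
Theorem \ref{thm:universal} also recovers the implication from conformal removability to Sobolev removability proved in \cite{OpenAI,Ntalampekos}, without any uniformization by circle domains. If $K$ is conformally removable, then $|K|=0$ and $X(K)=\{\id\}$. So the identity is universal, and every element of $\cD(K)$ is a limit of smooth functions in $W^{1,2}_{\loc}(\C)$.
\end{remark}

\end{document}
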